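\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\cN}{\mathcal N}
\newcommand{\cM}{\mathcal M}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\cI}{\mathcal I}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cB}{\mathcal B}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cE}{\mathcal E}
\newcommand{\jb}[1]{\langle #1\rangle}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Modified scattering at energy regularity]{Modified scattering for the cubic Schr\"odinger equation on product spaces at energy regularity}
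\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the cubic Schr\"odinger equation on $\R\times\T^d$. On the square torus, for $1\le d\le4$, we prove modified scattering and construct modified wave operators for small data with one periodic derivative (none if $d=1$) and slightly more than half a derivative and half a power of decay along $\R$. For $d=4$ none of these three exponents can be lowered. The method extends to irrational tori. For almost every flat torus it covers all dimensions, at any periodic regularity above scaling. We also show that on the square torus the smallness of the final data can be dropped when $d=1$, but not when $d\ge2$.
\end{abstract}
\maketitle

\section{Introduction}

This paper concerns the large time behavior of solutions of
\begin{equation}\label{NLS}
(i\partial_t+\Delta)U=|U|^2U,\qquad \Delta=\partial_x^2+\Delta_y,\qquad\Delta_y=\operatorname{div}(A\nabla_y),
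\end{equation}
where $(x,y)\in\R\times\T^d$, $\T=\R/2\pi\Z$, and $A$ is a symmetric positive definite matrix. Varying $A$ produces all flat tori, and $A=\mathrm{Id}$ is the square torus. We ask how much regularity, decay and smallness are needed for a solution to follow a resonant dynamics as $t\to+\infty$.

\subsection{Motivation and background}

On the line, small solutions of the cubic equation decay like $t^{-1/2}$ and acquire a logarithmic phase \cite{Oz,HN}. Hayashi and Naumkin \cite{HN} need only slightly more than half a derivative and half a power of $|x|$ in $L^2$. Hani, Pausader, Tzvetkov and Visciglia \cite{HPTV} discovered that on $\R\times\T^d$ the phase is replaced by the flow of the resonant system of the torus. They treated the square torus with $1\le d\le4$, for data that are small in a weighted space with at least $30$ derivatives. They deduced that $H^s$ norms can be unbounded for integers $s\ge30$. They also raised the questions of the optimal topology, of growth for all $s>1$, and of irrational tori.

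Liu \cite{Liu} reduced the hypothesis to $xU_0\in L^2$ and $U_0\in L^2_xH^s_y$ with $s>3d/2$. Gr\'ebert, Paturel and Thomann \cite{GPT} considered a nonresonant convolution potential, and Wilson and Yu \cite{WY} considered Diophantine rectangular tori. Camps and Staffilani \cite{CS} treated generic flat tori in every dimension, at a regularity above $d/2+2\nu$, where $\nu$ is a Diophantine exponent. All these results use more than $d/2$ periodic derivatives. Large final data have been handled in Euclidean space \cite{GV,KM,SW}. On $\T^2$ itself, unbounded $H^s$ orbits for all $s>1$ were recently constructed by Chen \cite{Chen}.

\subsection{Statement of the results}

We write $F(t)=e^{-it\Delta}U(t)$ for the profile of $U$, and use the norms
\[
\|F\|_{S^{\sigma,\rho,s}}=\|\jb{x}^\sigma F\|_{L^2_xH^s_y}+\|\jb{D_x}^\rho F\|_{L^2_xH^s_y}.
\]
The resonant system is $i\partial_\tau G=\cR[G,G,G]$, where
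\begin{equation}\label{RS}
\widehat{\cR[F^1,F^2,F^3]}(\xi,p)=\sum_{\substack{p_1-p_2+p_3=p\\(p_1-p_2)\cdot A(p_3-p_2)=0}}\widehat{F^1}(\xi,p_1)\overline{\widehat{F^2}(\xi,p_2)}\widehat{F^3}(\xi,p_3).
\end{equation}

\begin{theorem}\label{Scat}
Let $A=\mathrm{Id}$ and $1\le d\le4$. Put $b=0$ if $d=1$ and $b=1$ otherwise. Fix $s\ge b$, $\frac12<\sigma'<\sigma$ and $\frac12<\rho'<\rho$. When $d=1$ or $s>\frac{d-1}2$, one may also take $\rho'=\rho=0$. Let $S^+=S^{\sigma,\rho,s}$ and $S=S^{\sigma',\rho',s}$.

There are $\varepsilon_0,c>0$ such that, if $\varepsilon=\|U_0\|_{S^+}\le\varepsilon_0$, then \eqref{NLS} has a solution with $U(0)=U_0$, $F\in C([0,\infty);S^+)$ and $\|F(t)\|_{S^+}\lesssim\varepsilon\jb{t}^{1/100}$. Moreover, there is a solution $G$ of the resonant system with $\|G(0)\|_S\lesssim\varepsilon$ such that, for $t\ge1$,
\begin{equation}\label{Asymp}
\|F(t)-G(\pi\ln t)\|_S\lesssim\varepsilon^3t^{-c},\qquad\|U(t)\|_{L^\infty_xH^b_y}\lesssim\varepsilon t^{-1/2}.
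\end{equation}
\end{theorem}

\begin{theorem}\label{Wave}
In the same setting, let $G$ solve the resonant system with $\varepsilon=\|G(0)\|_{S^+}\le\varepsilon_0$. Then \eqref{NLS} has a solution with $F\in C([0,\infty);S)$ and $\|U(0)\|_S\lesssim\varepsilon$ that satisfies \eqref{Asymp}.
\end{theorem}

For example, on $\R\times\T$ it is enough that $\jb{x}^\sigma U_0$ be small in $L^2$ for some $\sigma>1/2$. These theorems contain Theorems 1.1 and 1.2 of \cite{HPTV}, and their hypotheses cover the initial data of \cite{Liu}; see Remark \ref{Compare}.

We turn to other tori. Call $A$ \emph{Diophantine} if, for some $\nu>0$, every nonzero value of $u\cdot Av$ with $u,v\in\Z^d$ satisfies $|u\cdot Av|\gtrsim(|u||v|)^{-\nu}$. Call it \emph{nonresonant} if in addition $u\cdot Av\ne0$ whenever $u,v\ne0$; this is the condition of \cite{CS}. Almost every $A$ is nonresonant, by the Borel--Cantelli lemma, and so is every $A$ when $d=1$. Without arithmetic conditions we use, as in \cite{Liu}, the \emph{fibre system}
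\begin{equation}\label{Fibre}
(i\partial_t+\Delta_y)W=\frac\pi t|W|^2W,\qquad W(t,\xi,y)=e^{it\Delta_y}\widehat G(t,\xi,y),\qquad t\ge1.
\end{equation}

\begin{theorem}\label{Tori}
Let $\frac12<\sigma'<\sigma$ and $\frac12<\rho'<\rho$. Theorems \ref{Scat} and \ref{Wave} hold with $S^+=S^{\sigma,\rho,s}$ and $S=S^{\sigma',\rho',s'}$ in each of the following cases.
\begin{enumerate}
\item[(i)] Either $d\in\{2,3\}$ and $A$ is arbitrary, or $d=4$ and $A$ is diagonal; $b=1\le s'=s$; and $G(\pi\ln t)$, $G(0)$ are replaced by $G(t)$, $G(1)$, where $G$ solves \eqref{Fibre}.
\item[(ii)] $d$ and $A$ are as in (i), $A$ is Diophantine, and $b=1\le s'<s$.
\item[(iii)] $d\ge2$ is arbitrary, $A$ is nonresonant, and $\frac{d-2}2<b\le s'<s$.
\end{enumerate}
\end{theorem}

The next result determines, for square tori, whether the final data have to be small.

\begin{theorem}\label{Large}
\begin{enumerate}
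\item[(i)] Let $A$ be nonresonant; this includes $d=1$. Let $G$ solve the resonant system with Schwartz data of any size. For every $k$ there are $T,c>0$ and a solution of \eqref{NLS} on $[T,\infty)$ with $\|F(t)-G(\pi\ln t)\|_{S^{k,k,k}}\lesssim t^{-c}$.
\item[(ii)] Let $A=\mathrm{Id}$ and $d\ge2$. There is a global solution $G$ of the resonant system, with Schwartz data, such that
\[
\liminf_{t\to+\infty}\sup_\xi\|\widehat F(t,\xi)-\widehat G(\pi\ln t,\xi)\|_{L^2_y}>0
\]
for every solution $U\in C([T,\infty);H^1\cap L^4)$ of \eqref{NLS} with $xU(T)\in L^2$ and $\sup_t\|\partial_xU\|_{L^2}<\infty$. In particular, for $2\le d\le4$, no solution satisfies $\|F(t)-G(\pi\ln t)\|_{S^{1,1,1}}\to0$.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{Sharp}
Let $A=\mathrm{Id}$ and $\sigma,\rho\ge0$.
\begin{enumerate}
\item[(i)] If $s>0$ and $s+\min(0,\rho-\frac12)<\frac{d-2}2$, there are times $t_j\to0$ and smooth solutions on $[0,t_j]$ whose profiles satisfy $\|F_j(0)\|_{S^{\sigma,\rho,s}}\to0$ and $\|F_j(t_j)\|_{S^{\sigma,\rho,s}}\to\infty$.
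\item[(ii)] If $\sigma\le\frac12$, the second bound in \eqref{Asymp} does not hold uniformly over small data in $S^{\sigma,\rho,s}$.
\end{enumerate}
\end{theorem}

Thus Theorem \ref{Scat} with $s=1$ fails for $d\ge5$. For $d=4$ it fails when $0<s<1$, when $s=1$ and $\rho<\frac12$, and when $\sigma\le\frac12$. Finally, combining Theorem \ref{Wave} with the resonant cascades of \cite{HPTV} gives the following.

\begin{corollary}\label{Cascade}
Let $A=\mathrm{Id}$, $d\ge2$, and let $s>1$ be real. There are solutions of \eqref{NLS}, with arbitrarily small data in $H^s(\R\times\T^d)$, such that $\|U(t_k)\|_{H^s}\gtrsim\exp(c(\log\log t_k)^{1/2})$ along a sequence $t_k\to+\infty$.
\end{corollary}

\subsubsection{Comments}
\begin{itemize}
\item We do not treat large \emph{initial} data, even for $d=1$. Theorem \ref{Large} concerns final data only.
\item We do not settle the case of smooth data on the square torus with $d\ge5$. The only ingredient missing there is Lemma \ref{Zbound}: we know no conserved quantity of the resonant system that controls $H^{(d-2)/2}_y$. We also do not know whether $s<1$ is possible on the square torus for $d=2,3$.
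\item Theorem \ref{Tori}(iii) loses an arbitrarily small amount of periodic regularity. It therefore does not contain the uniform bound in the top Sobolev norm proved in \cite{CS}.
\end{itemize}

\subsection{Overview of proof}

From \cite{HPTV} we keep two ideas. The norm $\sup_\xi\|\widehat F(\xi)\|_{H^b_y}$ is conserved by the resonant flow while stronger norms grow slowly, and Strichartz estimates on the torus make this weak norm sufficient. We replace the normal form analysis by three steps.

\subsubsection{Discrete time}
We view \eqref{NLS} as an equation on $\T^d$ with values in a Hilbert space of functions of $x$. The critical local theory of \cite{HTT,KV} then applies on the intervals $[2\pi n^2,2\pi(n+1)^2]$, where the nonlinearity has size $1/n$. Up to summable errors, each step of the flow is its first Picard iterate. On the square torus this iterate is an average over whole periods, so the resonant system appears with no loss of periodic derivatives.

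\subsubsection{The main estimate}
Two factors of the Picard iterate must be estimated in the weak norm. The difficulty is that a fast wave crosses many values of $\xi$ in unit time, so the supremum in $\xi$ cannot be taken outside the Strichartz norm. Such a wave, however, crosses each value only once. The resulting error is therefore paid once per interval, and becomes negligible on intervals of length $\sqrt t$ (Lemma \ref{Fast}).

\subsubsection{Shadowing}
All estimates combine into one trilinear bound in a time dependent norm, shared by \eqref{NLS} and its limit system. A single shadowing lemma then gives both modified scattering and the wave operators.

\subsection*{Organization of the paper}
Notation is fixed in Section \ref{SNot}, and the nonlinearity is analyzed in Section \ref{SStruc}. Section \ref{SRes} concerns the limit systems. Wave operators are built in Section \ref{SWave}, and modified scattering is proved in Section \ref{SScat}. Section \ref{SSharp} proves Theorem \ref{Sharp}. The estimates on the torus are in Section \ref{SAdd}, which can be read first.

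\section{Notations}\label{SNot}

\subsection{Standard notations}
The torus carries its normalized measure. We set $\widehat F(\xi)=\frac1{2\pi}\int e^{-ix\xi}F(x,\cdot)\,dx$, a function of $y$ whose Fourier coefficients are $\widehat F(\xi,p)$. The norm of $H^s_y$ is defined with $\jb p^2=1+p\cdot Ap$. The exponent $b$ always satisfies one of the conditions
\begin{equation}\label{Hb}
d=1,\ b=0;\qquad d\ge2,\ b>\tfrac{d-2}2;\qquad d=4,\ A\text{ diagonal},\ b=1 .
\end{equation}

Fix $\varphi\in C_c^\infty(\R;[0,1])$, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. We use three dyadic decompositions, in which $P_{\le N}$ stands for $\mathbf 1_{\jb p\le N}$, for $\varphi(x/N)$ or for $\varphi(D_x/N)$. In each case $P_N=P_{\le N}-P_{\le N/2}$ and $P_{\le1/2}=0$.

Trilinear operators are antilinear in their second argument. Telescoping gives $\cT[F^1,F^2,F^3]=\sum_{i=1}^3\sum_N\cT_{i,N}$, where $\cT_{i,N}$ has $P_N$ on the $i$th argument and $P_{\le N}$ or $P_{\le N/2}$ on the others. For all our operators $\cT_{i,N}$ is localized at scale $\lesssim N$. Schur's test then yields the \emph{Leibniz rule}
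\begin{equation}\label{Leib}
\sum_NN^{2r}\|P_N\cT[F^1,F^2,F^3]\|_X^2\lesssim\sum_{i,N}N^{2r}\|\cT_{i,N}\|_X^2,\qquad r>0,
\end{equation}
for any norm $X$ on which the $P_N$ are uniformly bounded.

\subsection{Duhamel formula}
For functions of $x$, let $M_t=e^{ix^2/4t}$ and
\[
\cI^t[f,g,h]=e^{-it\partial_x^2}\big(e^{it\partial_x^2}f\,\overline{e^{it\partial_x^2}g}\,e^{it\partial_x^2}h\big),\qquad\widehat{\cJ[f,g,h]}=\widehat f\,\overline{\widehat g}\,\widehat h .
\]
As in \cite{HN}, we use the identities
\begin{equation}\label{Factor}
e^{it\partial_x^2}f=\sqrt{\tfrac\pi{it}}\,M_t\,\widehat{M_tf}\big(\tfrac x{2t}\big),\qquad\cI^t[f,g,h]=\tfrac\pi tM_t^{-1}\cJ[M_tf,M_tg,M_th].
\end{equation}
They show that $\cI^t$, like $\cJ$, respects localization in $x$ as well as in $\xi$.

The \emph{lift} of a trilinear operator $\cK^t$ acting at fixed $y$ is
\[
e^{-it\Delta_y}\cK^t[e^{it\Delta_y}F^1,e^{it\Delta_y}F^2,e^{it\Delta_y}F^3].
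\]
Let $\cN^t$ and $\cM^t$ be the lifts of $\cI^t$ and $\cJ$. Then \eqref{NLS}, \eqref{Fibre}, and the resonant system in the time $t=e^{\tau/\pi}$, all take the form
\begin{equation}\label{Three}
i\partial_tF=\cT^t[F,F,F],\qquad\cT^t=\cN^t,\quad\tfrac\pi t\cM^t,\quad\tfrac\pi t\cR\quad\text{respectively}.
\end{equation}
The operator $\cM^t$ is given by the sum \eqref{RS} over all $p_1-p_2+p_3=p$, with the factor $e^{it\Omega}$, where $\Omega=2(p_1-p_2)\cdot A(p_3-p_2)$. Hence, on functions with finitely many periodic modes,
\begin{equation}\label{Mean}
\cR=\lim_{L\to\infty}\frac1L\int_0^L\cM^t\,dt .
\end{equation}

Let $T_n=2\pi n^2$ and $I_n=[T_n,T_{n+1}]$ for $n\ge1$. We write $\cT_n$ (that is, $\cN_n$, $\cM_n$ or $\cR_n$) for $\int_{I_n}\cT^t\,dt$ applied to arguments independent of time. We write $\Phi^{\cT}_n$ for the flow of \eqref{Three} from $T_n$ to $T_{n+1}$, and $(\Phi_n^{\cT})^{-1}$ for the backward flow.

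\subsection{Norms}
Let $\Sigma^{\sigma,\rho}$ be the Hilbert space of $f$ with $\jb x^\sigma f,\jb{D_x}^\rho f\in L^2(\R)$, so that $S^{\sigma,\rho,s}=H^s(\T^d;\Sigma^{\sigma,\rho})$. We put $\|F\|_{Z^r}=\sup_\xi\|\widehat F(\xi)\|_{H^r_y}$. For $\sigma>\frac12$ this is controlled by $\|F\|_{S^{\sigma,\rho,r}}$. To the space $S^{\sigma,\rho,s}$ and a small $\delta>0$ we attach the norms
\begin{equation}\label{nNorm}
\|F\|_n=\|F\|_{Z^b}+n^{-\delta}\big(\|F\|_{S^{\sigma,\rho,b}}+\|F\|_{Z^s}\big)+n^{-2\delta}\|F\|_{S^{\sigma,\rho,s}}.
\end{equation}

For a Hilbert space $\cH$ and a right continuous $f:I\to\cH$, let
\[
\|f\|_{V^2}^2=\sup_t\|f(t)\|_\cH^2+\sup_{t_0<\dots<t_m}\sum_k\|f(t_k)-f(t_{k-1})\|_\cH^2 .
\]
Following \cite{HTT}, an $\cH$-valued function on $I\times\T^d$ with Fourier coefficients $F(t,p)$ is given the norm
\[
\|F\|^2_{Y^r(I;\cH)}=\sum_p\jb p^{2r}\|F(\cdot,p)\|_{V^2}^2 .
\]
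It dominates the norm of $L^\infty_tH^r(\T^d;\cH)$, and equals it for functions independent of $t$.

\section{Structure of the nonlinearity}\label{SStruc}

In this section $S=S^{\sigma,\rho,s}$ with $\sigma>\frac12$, $\rho\ge0$ and $s\ge b$. We put $\gamma_0=\frac14\min(\sigma-\frac12,1)$.

\begin{proposition}\label{Struc}
Let $\cT$ be any of the three nonlinearities in \eqref{Three}.
\begin{enumerate}
\item[(i)] There is $\delta_0(\sigma)\in(0,\gamma_0]$ such that, for $0<\delta\le\delta_0$,
\[
\|\cT_n[F^1,F^2,F^3]\|_n\lesssim n^{-1}\|F^1\|_n\|F^2\|_n\|F^3\|_n .
\]
\item[(ii)] There is $c_0>0$ such that, for data with $\|F\|_S\le c_0n^{1/2}$ at either endpoint of $I_n$, the solution exists on $I_n$ and stays within $Cn^{-1}\|F\|_S^3$ of $F$ in $S$. Moreover $(\Phi^{\cT}_n)^{\pm1}F=F\mp i\cT_n[F,F,F]+\cE_n^\pm(F)$, where $\cE_n^\pm(0)=0$ and
\[
\|\cE_n^\pm(F)-\cE_n^\pm(F')\|_S\lesssim n^{-2}(\|F\|_S+\|F'\|_S)^4\|F-F'\|_S .
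\]
\item[(iii)] Let $\|F^j\|_S\le1$. For $0\le\theta<1$,
\begin{equation}\label{NM}
\|(\cN_n-\cM_n)[F^1,F^2,F^3]\|_{S^{\theta\sigma,\theta\rho,s}}\lesssim n^{-1-(1-\theta)/2}.
\end{equation}
If $A=\mathrm{Id}$ and $s'=s$, or if $A$ is Diophantine and $b\le s'<s$, then
\begin{equation}\label{MR}
\|(\cM_n-\cR_n)[F^1,F^2,F^3]\|_{S^{\sigma,\rho,s'}}\lesssim n^{-1-\gamma}.
\end{equation}
Here $\gamma=1$ in the first case, and $\gamma=\min(1,s-s')/(6d+4\nu)$ in the second.
\end{enumerate}
\end{proposition}

We prove this at the end of the section, after two lemmas.

\subsection{Estimates on the line}

\begin{lemma}\label{Line}
Let $\Sigma=\Sigma^{\sigma,\rho}$ and $\|f^j\|_\Sigma\le1$. Omitting the arguments $f^1,f^2,f^3$, we have for $t\ge1$ and $0\le\theta\le1$
\[
\|\cJ\|_\Sigma+t\|\cI^t\|_\Sigma\lesssim1,\qquad\|\cI^t-\tfrac\pi t\cJ\|_{\Sigma^{\theta\sigma,\theta\rho}}\lesssim t^{-1-(1-\theta)/4}.
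\]
If $\rho>\frac12$, then also $\|\cI^t\|_\Sigma\lesssim1$ for all $t\ge0$.
\end{lemma}

\begin{proof}
For each $i$ we have $\|\cJ\|_{L^2}\lesssim\|f^i\|_{L^2}\prod_{j\ne i}\|f^j\|_{L^1}$. By \eqref{Factor}, $t\cI^t$ obeys the same bound. If $\rho>\frac12$, Sobolev embedding gives this bound for $\cI^t$ with $H^\rho$ in place of $L^1$. The estimates in $\Sigma$ now follow from \eqref{Leib} in $x$ and in $\xi$.

Next, $\|(M_t^{\pm1}-1)f\|_{L^2}\lesssim t^{-1/4}\|f\|_\Sigma$. Removing the three inner factors $M_t$ in \eqref{Factor} one at a time, and then the outer one, gives the difference estimate for $\theta=0$. H\"older's inequality gives the other values of $\theta$.
\end{proof}

\subsection{The high frequency estimate}
Define
\[
\cB_n(F,G)=\frac1{|I_n|}\int_{I_n}\int_{\R\times\T^d}|e^{it\Delta_y}\widehat{M_tF}|^2\,|e^{it\Delta_y}\widehat{M_tG}|^2\,d\xi\,dy\,dt
\]
and $\|F\|_{B^r}=\|F\|_{Z^r}+n^{-\gamma_0}\|\jb x^\sigma F\|_{L^2_xH^r_y}$. All three kinds of $P_{\le N}$ are uniformly bounded on $B^r$.

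\begin{lemma}\label{Fast}
For $r\ge0$, and with $P_N$ acting on periodic frequencies,
\[
\cB_n(F,G)\lesssim\|F\|_{B^b}^2\|G\|_{L^2}^2,\qquad\sum_NN^{2r}\cB_n(P_NF,P_{\le N}G)\lesssim\|F\|_{B^r}^2\|G\|^2_{L^2_xH^b_y}.
\]
The second bound also holds with $P_{\le N/2}$ in place of $P_{\le N}$.
\end{lemma}

\begin{proof}
Let $\beta\in\{0,b\}$, and let the $\Pi_N$ be projections onto sets of periodic frequencies. We show that $\sum_N\cB_n(F^{(N)},\Pi_NG)$ is bounded by a constant times
\begin{equation}\label{Goal}
\|G\|^2_{L^2_xH_y^{b-\beta}}\Big(\sup_\xi\sum_N\|\widehat{F^{(N)}}(\xi)\|_{H^\beta_y}^2+n^{-2\gamma_0}\sum_N\|\jb x^\sigma F^{(N)}\|^2_{L^2_xH^\beta_y}\Big).
\end{equation}
The first claim is the case of a single term with $\beta=b$. The second is the case $F^{(N)}=N^rP_NF$ with $\beta=0$.

Put $\lambda=n^{1/4}$, and let $w_N$ be the Fourier transform in $x$ of $\varphi(x/\lambda)F^{(N)}$. For $t\in I_n$ we have $|M_t-\varphi(x/\lambda)|\lesssim\mathbf 1_{|x|\ge\lambda}+n^{-3/2}$. The Cauchy--Schwarz inequality in $x$ gives
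\[
\sup_\xi\big|e^{it\Delta_y}\big(\widehat{M_tF^{(N)}}-w_N\big)(\xi,y)\big|\lesssim n^{-\gamma_0}\|\jb x^\sigma e^{it\Delta_y}F^{(N)}(\cdot,y)\|_{L^2_x}.
\]
By Plancherel's theorem in $\xi$ and Lemma \ref{Bil} with $\cH=\cH'=L^2_x$, this difference is accounted for in \eqref{Goal}. With $W_N(t,\xi,y)=e^{it\Delta_y}w_N(\xi,y)$, it remains to bound
\begin{equation}\label{Main}
\sum_N\big\|W_N\,e^{it\Delta_y}\Pi_N\widehat{M_tG}\big\|^2_{L^2(I_n\times\R\times\T^d)}.
\end{equation}

Cut $G$ into pieces supported in $x_0\le x<x_0+\lambda$, where $x_0\in\lambda\Z$. The corresponding products have inverse Fourier transforms supported in $|x-x_0|\le3\lambda$, so they are almost orthogonal. We may therefore assume that $G$ is one such piece. Let $h(t)=\frac1{4t}-\frac1{4T_n}$, so that $|h|\lambda^2\le1$. Then
\[
M_tG=e^{-ihx_0^2}\sum_{k\ge0}\frac{(ih\lambda^2)^k}{k!}e^{2ihx_0x}H_k,\qquad H_k=\Big(\frac{x-x_0}\lambda\Big)^{2k}M_{T_n}G,
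\]
and the norm of $H_k$ in $L^2_xH_y^{b-\beta}$ is at most that of $G$. By the triangle inequality we may replace $\widehat{M_tG}(\xi)$ by $\widehat H(\xi-\zeta(t))$, where $H$ is one of the $H_k$ and $\zeta(t)=2x_0h(t)$. After a translation in $\xi$, \eqref{Main} becomes
\[
\sum_N\int_\R\int_{I_n}\int_{\T^d}|W_N(t,\xi+\zeta(t),y)|^2\,|e^{it\Delta_y}\Pi_N\widehat H(\xi,y)|^2\,dy\,dt\,d\xi .
\]

Fix $\xi$ and divide $I_n$ into $O(n)$ intervals $I^m$ of length at most $1$. Since $\zeta$ is monotone, the intervals $J^m=\xi+\zeta(I^m)$ have disjoint interiors. Choose $\eta_m\in J^m$. For $t\in I^m$,
\[
|W_N(t,\xi+\zeta(t),y)|^2\le|W_N(t,\eta_m,y)|^2+\int_{J^m}\big(|W_N|^2+|\partial_\eta W_N|^2\big)(t,\eta,y)\,d\eta .
\]
For fixed $\eta$, the functions on the right are free waves on $\T^d$. Apply the scalar case of Lemma \ref{Bil} on $I^m$, discard $\Pi_N$, and then sum over $N$ and $m$ and integrate in $\xi$. This bounds \eqref{Main} by a constant times
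\[
\|G\|^2_{L^2_xH_y^{b-\beta}}\Big(n\sup_\eta\sum_N\|w_N(\eta)\|^2_{H^\beta_y}+\sum_N\|w_N\|^2_{H^1_\xi H^\beta_y}\Big).
\]
Now $w_N$ is the convolution of $\widehat{F^{(N)}}$ with a kernel that is bounded in $L^1$ and independent of $N$. Also $\|w_N\|^2_{H^1_\xi H^\beta_y}\lesssim\lambda^2\|F^{(N)}\|^2_{L^2_xH^\beta_y}$ and $\lambda^2\le n^{1-2\gamma_0}$. Dividing by $|I_n|\sim n$ gives \eqref{Goal}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Struc}]
\emph{Part (ii).} By Lemmas \ref{Line} and \ref{Transfer}, the Duhamel terms of $\cN^t$ and $\frac\pi t\cM^t$ are trilinear on $Y^s(I_n;\Sigma^{\sigma,\rho})$ with norm $O(|I_n|/T_n)=O(1/n)$. By the same lemmas and \eqref{Mean}, $\cR$ is bounded on $S$, so its Duhamel term has the same bound on $C(I_n;S)$. The contraction principle gives the solution $F(\cdot)$. The map $F\mapsto F(\cdot)-F$ has size $O(n^{-1}\|F\|_S^3)$, and Lipschitz constant $O(n^{-1}R^2)$ on the ball of radius $R$. Substituting this in the Duhamel formula gives the claim on $\cE_n^\pm$.

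\emph{Part (iii).} Estimate \eqref{NM} follows from Lemmas \ref{Line} and \ref{Transfer}. If $A=\mathrm{Id}$, then $\cM^t$ is $2\pi$-periodic with mean $\cR$, and $|I_n|\in2\pi\Z$. Hence
\[
\cM_n-\cR_n=\int_{I_n}\Big(\frac\pi t-\frac\pi{T_n}\Big)(\cM^t-\cR)\,dt ,
\]
and Lemma \ref{Transfer} bounds this by $Cn^{-2}$.

If $A$ is Diophantine, cut the arguments at the periodic frequency $N=n^{1/(6d+4\nu)}$. A term with a high frequency argument is $O(n^{-1}N^{s'-s})$ in $S^{\sigma,\rho,s'}$, both for $\cM_n$ and for $\cR_n$. The low frequency part of the difference consists of $O(N^{3d})$ interactions with $\Omega\ne0$. For each of them $|\int_{I_n}e^{it\Omega}t^{-1}dt|\lesssim n^{-2}N^{2\nu}$, so together they contribute $O(n^{-3/2})$. This proves \eqref{MR}.

\emph{Part (i).} Let $\{i,j,k\}=\{1,2,3\}$. By \eqref{Factor} and the Cauchy--Schwarz inequality,
\[
|\langle\cN_n[F^1,F^2,F^3],K\rangle_{L^2}|\lesssim n^{-1}\cB_n(F^j,F^i)^{1/2}\cB_n(F^k,K)^{1/2}.
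\]
Lemma \ref{Fast} thus gives $\|\cN_n\|_{L^2}\lesssim n^{-1}\cB_n(F^j,F^i)^{1/2}\|F^k\|_{B^b}$. Fix $i$, and apply \eqref{Leib} in the periodic frequency. When $P_N$ falls on $F^i$, use the first bound of Lemma \ref{Fast}. When it falls on another argument, call that argument $F^j$ and use the second bound. For $r\ge b$ we obtain
\[
n\|\cN_n\|_{L^2_xH^r_y}\lesssim\|F^i\|_{L^2_xH^r_y}\|F^j\|_{B^b}\|F^k\|_{B^b}+\|F^i\|_{L^2_xH^b_y}\big(\|F^j\|_{B^r}\|F^k\|_{B^b}+\|F^j\|_{B^b}\|F^k\|_{B^r}\big).
\]
(For $r=0$ no decomposition is needed.) Since $i$ is arbitrary, \eqref{Leib} in $x$ and in $\xi$ yields
\begin{equation}\label{Tame}
n\|\cN_n\|_{S^{\sigma,\rho,r}}\lesssim\sum_{(i,j,k)}\big(\|F^i\|_{S^{\sigma,\rho,r}}\|F^j\|_{B^b}+\|F^i\|_{S^{\sigma,\rho,b}}\|F^j\|_{B^r}\big)\|F^k\|_{B^b}.
\end{equation}
The same proof applies to $\cM_n$ and to $(nL)^{-1}\int_0^L\cM^tdt$ for $L\ge1$. In these cases $M_t$ is absent, and Lemma \ref{Fast} is simply Lemma \ref{Bil} at fixed $\xi$. By \eqref{Mean}, the bound \eqref{Tame} therefore holds for $\cR_n$ too.

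Normalize $\|F^j\|_n=1$. For $\delta\le\gamma_0$ we have $\|F^j\|_{B^b}\lesssim1$ and $\|F^j\|_{B^s}\lesssim n^\delta$. So \eqref{Tame} is $O(n^\delta)$ for $r=b$ and $O(n^{2\delta})$ for $r=s$, as required.

It remains to bound the $Z^b$ and $Z^s$ norms. For $\cM_n$ and $\cR_n$, the scalar case of Lemma \ref{Transfer} at fixed $\xi$ gives the bounds $Cn^{-1}$ and $Cn^{-1+\delta}$. Choose $\theta<1$ with $\theta\sigma>\frac12$. By \eqref{NM}, $\|\cN_n-\cM_n\|_{Z^s}\lesssim n^{-1-(1-\theta)/2+6\delta}$, which is $O(n^{-1})$ if $12\delta\le1-\theta$.
\end{proof}

\section{The resonant system}\label{SRes}

We now fix one of the settings of Theorems \ref{Scat} and \ref{Tori}. Let $\Phi_n=\Phi_n^{\cN}$, and let $\Psi_n$ be the limit flow. This is $\Phi_n^{\cM}$ in Theorem \ref{Tori}(i), and $\Phi_n^{\cR}$ otherwise. By Proposition \ref{Struc}(ii) and (iii), there is $\gamma\in(0,\frac12]$ such that
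\begin{equation}\label{Cons}
\|\Phi_n^{\pm1}F-\Psi_n^{\pm1}F\|_S\lesssim n^{-1-\gamma}\|F\|_{S^+}^3\qquad\text{if }\|F\|_{S^+}\le c_0n^{1/4}.
\end{equation}
Fix $0<\delta\le\min(\gamma/100,\delta_0(\sigma),\delta_0(\sigma'))$. We denote by $\|\cdot\|_n\le\|\cdot\|_n^+$ the norms \eqref{nNorm} attached to $S$ and $S^+$.

\subsection{Bounds on solutions}
When $A$ is nonresonant, only $p_1=p_2$ and $p_3=p_2$ occur in \eqref{RS}. The resonant flow is then
\begin{equation}\label{Explicit}
\widehat G(\tau,\xi,p)=e^{-i\tau\omega_p(\xi)}\widehat G(0,\xi,p),\qquad\omega_p=2\sum_q|\widehat G(0,\cdot,q)|^2-|\widehat G(0,\cdot,p)|^2 .
\end{equation}

\begin{lemma}\label{Zbound}
If $\|F\|_{S^+}\le c_0n^{1/4}$, then $\|\Psi_nF\|_{Z^b}\le\|F\|_{Z^b}+Cn^{-2}\|F\|_{Z^b}^3$.
\end{lemma}

\begin{proof}
The resonant flow conserves $\|\widehat G(\xi)\|_{H^b_y}$ for each $\xi$. In Theorem \ref{Tori}(iii) this follows from \eqref{Explicit}. For $b\in\{0,1\}$ it follows by symmetrization, because $\jb p^{2b}-\jb{p_1}^{2b}+\jb{p_2}^{2b}-\jb{p_3}^{2b}=0$ in \eqref{RS}.

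For the fibre system, at fixed $\xi$, the quantity $\|W\|_{H^1_y}^2+\frac\pi{2t}\|W\|_{L^4_y}^4$ is nonincreasing. This is a direct computation for smooth solutions. It passes to the limit because Lemma \ref{Transfer} gives persistence of regularity and Lipschitz dependence in $H^1_y$ on $I_n$ (decrease $c_0$ if necessary). Since $H^1_y\subset L^4_y$ for $d\le4$, we get $\|W(T_{n+1})\|_{H^1_y}^2\le\|W(T_n)\|_{H^1_y}^2+Cn^{-2}\|W(T_n)\|_{H^1_y}^4$.
\end{proof}

\begin{lemma}\label{Global}
Let $\Theta_n$ be $\Phi_n$ or $\Psi_n$. Assume that
\begin{equation}\label{Zinc}
\|\Theta_nF\|_{Z^b}\le\|F\|_{Z^b}+Cn^{-1-\gamma}\|F\|^3_{S^+}\qquad\text{whenever }\|F\|_{S^+}\le c_0n^{1/4}.
\end{equation}
If $\varepsilon=\|F_1\|_{S^+}$ is small enough, then $F_{n+1}=\Theta_nF_n$ is defined for all $n$, and $\|F_n\|_n^+\lesssim\varepsilon$.
\end{lemma}

\begin{proof}
Let $\eta=2\|F_1\|_1^+\sim\varepsilon$, and suppose that $\|F_m\|_m^+\le\eta$ for all $m\le n$. Then $\|F_m\|_{S^+}\le\eta m^{2\delta}$, and Proposition \ref{Struc}(i),(ii) gives $\|F_{m+1}-F_m\|_m^+\lesssim\eta^3/m$. Summing over $m\le n$, the two terms of \eqref{nNorm} with weight $n^{-\delta}$ increase by $O(\eta^3n^\delta)$, and the last term by $O(\eta^3n^{2\delta})$, before the weights are applied. By \eqref{Zinc}, the $Z^b$ norm increases by at most $C\eta^3\sum m^{-1-\gamma+6\delta}\lesssim\eta^3$. Hence $\|F_{n+1}\|^+_{n+1}\le\eta/2+C\eta^3\le\eta$.
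\end{proof}

\subsection{An unstable orbit}

\begin{proof}[Proof of Theorem \ref{Large}(ii)]
We use the heteroclinic orbit of \cite{CKSTT}, in the form recalled in \cite[Section 4.2]{HPTV}. Let $\widehat G$ equal $a_0(\tau,\xi)$ at $p=\pm(1,1,0,\dots,0)$, equal $a_1(\tau,\xi)$ at $p=\pm(1,-1,0,\dots,0)$, and vanish elsewhere. With $\mu=|a_0|^2+|a_1|^2$, the resonant system reduces to
\[
i\partial_\tau a_j=(4\mu-|a_j|^2)a_j+2a_{1-j}^2\overline{a_j},\qquad j=0,1.
\]
It has the solutions $a_0=e^{-3i\mu\tau}\beta_0$, $a_1=e^{-3i\mu\tau-i\pi/3}\beta_1$, where the $\beta_j$ are real and
\[
\partial_\tau\beta_0=-\sqrt3\,\beta_1^2\beta_0,\qquad\partial_\tau\beta_1=\sqrt3\,\beta_0^2\beta_1 .
\]
Choose $\beta_0=\varphi(\xi)$ and $\beta_1=\xi\varphi(\xi)$ at $\tau=0$. For $|\xi|\le1$ we have $\mu=1+\xi^2$ and $\beta_1/\beta_0=\xi e^{\sqrt3\mu\tau}$. Take $\tau=\pi\ln t$ and $\xi_t=t^{-\sqrt3\pi}$. Then $|a_0(\tau,0)|=1$, while $|a_0(\tau,\xi_t)|^2\le(1+\xi_t^2)/2$.

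For $U$ as in the statement, the usual truncated virial computation gives $\|xU(t)\|_{L^2}\lesssim t$. Hence $\|xF(t)\|_{L^2}=\|(x+2it\partial_x)U(t)\|_{L^2}\lesssim t$, and
\[
\|\widehat F(t,\xi_t)-\widehat F(t,0)\|_{L^2_y}\lesssim t\,\xi_t^{1/2}\to0 .
\]
So $\widehat F$ cannot be close to $\widehat G$ at both $0$ and $\xi_t$. For the last assertion, note that $S^{1,1,1}\subset H^1\cap L^4$ when $d\le4$ and that $\|\partial_xG\|_{L^2}$ is conserved. Convergence in $S^{1,1,1}$ would therefore bound $\|\partial_xU\|_{L^2}$.
\end{proof}

\section{Modified wave operators}\label{SWave}

\begin{lemma}\label{Shadow}
Let $\Theta_n$ be $\Phi_n$ or $\Psi_n$. There is a constant $C_*$ with the following property. Let $R>0$, $K=2\delta+C_*R^2$ and $\alpha\ge4K$. Assume that, for all $n\ge n_0$,
\[
R(n+1)^{2\delta}\le c_0n^{1/4},\qquad\|F_n\|_n\le R/2,\qquad\|\Theta_n^{-1}F_{n+1}-F_n\|_n\le\eta n^{-1-\alpha},
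\]
and that $(1+2/\alpha)\eta n_0^{-\alpha}\le R/2$. Then there is an orbit $G_n=\Theta_n^{-1}G_{n+1}$, $n\ge n_0$, with
\[
\|G_n-F_n\|_n\le(1+2/\alpha)\eta n^{-\alpha}.
\]
Two orbits that are bounded by $R$ in $\|\cdot\|_n$ and differ by $o(n^{-2K})$ in these norms coincide.
\end{lemma}

\begin{proof}
We have $\|\cdot\|_n\le(1+2\delta/n)\|\cdot\|_{n+1}$. With Proposition \ref{Struc}(i),(ii), this gives
\begin{equation}\label{Lip}
\|\Theta_n^{-1}F-\Theta_n^{-1}F'\|_n\le(1+K/n)\|F-F'\|_{n+1}\qquad\text{if }\|F\|_{n+1},\|F'\|_{n+1}\le R .
\end{equation}
Note that $\prod_{l=n}^{k-1}(1+K/l)\le(k/n)^{2K}$, which proves the last assertion.

Let $G^m_n$, $n\le m$, be the backward orbit starting from $G^m_m=F_m$. A descending induction using \eqref{Lip} gives
\[
\|G_n^m-F_n\|_n\le\eta\sum_{k\ge n}(k/n)^{2K}k^{-1-\alpha}\le(1+2/\alpha)\eta n^{-\alpha}\le R/2 .
\]
In particular the orbit stays in the ball where \eqref{Lip} holds. Likewise $\|G_n^{m+1}-G_n^m\|_n\le\eta(m/n)^{2K}m^{-1-\alpha}$, which is summable in $m$. We take $G_n=\lim_mG_n^m$.
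\end{proof}

\begin{proof}[Proof of Theorem \ref{Wave} and of its versions in Theorem \ref{Tori}]
Let $G_n$ be the value of the limit solution at $t=T_n$. By Lemmas \ref{Start}, \ref{Zbound} and \ref{Global}, $\|G_n\|_n^+\lesssim\varepsilon$. Since $G_n=\Psi_n^{-1}G_{n+1}$, \eqref{Cons} gives
\[
\|\Phi_n^{-1}G_{n+1}-G_n\|_n\lesssim\varepsilon^3n^{-1-\gamma+6\delta}.
\]
For small $\varepsilon$, Lemma \ref{Shadow} applies with $n_0=1$, $R\sim\varepsilon$, $\eta\sim\varepsilon^3$ and $\alpha=\gamma/2$. It produces a solution of \eqref{NLS} on $[T_1,\infty)$ whose profile satisfies
\[
\|F(T_n)\|_n\lesssim\varepsilon,\qquad\|F(T_n)-G_n\|_S\lesssim\varepsilon^3n^{2\delta-\gamma/2}.
\]
Lemma \ref{Start} extends it to $[0,T_1]$. Within $I_n$ both solutions move by $O(\varepsilon^3n^{-1+6\delta})$ in $S$. This proves the first bound in \eqref{Asymp}, with $c=\gamma/5$.

We also obtain $\|F(t)\|_{Z^b}+t^{-\delta}\|F(t)\|_S\lesssim\varepsilon$ for $t\ge1$. Let $\gamma_0$ be associated with $\sigma'$, so that $\delta\le\gamma_0$ and $2\gamma_0<\sigma'-\frac12$. Using \eqref{Factor} and $|M_t-1|\lesssim t^{-\gamma_0}|x|^{2\gamma_0}$, we find
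\begin{equation}\label{Decay}
\sqrt{t/\pi}\,\|U(t)\|_{L^\infty_xH^b_y}=\|M_tF(t)\|_{Z^b}\lesssim\|F(t)\|_{Z^b}+t^{-\gamma_0}\|F(t)\|_S\lesssim\varepsilon .\qedhere
\end{equation}
\end{proof}

\begin{proof}[Proof of Corollary \ref{Cascade}]
It suffices to treat $d=2$. By \cite[Proposition 4.8]{HPTV}, for each $s>1$ the resonant system on $\Z^2$ has a global solution $a\in C(\R;H^s_y)$ with $\|a(\tau_k)\|_{H^s_y}\gtrsim\exp(c(\log\tau_k)^{1/2})$ along a sequence $\tau_k\to\infty$. For small $\kappa>0$ put $\widehat G(\tau,\xi)=\kappa\varphi(\xi)a(\kappa^2\varphi(\xi)^2\tau)$. Apply Theorem \ref{Wave} with $\rho'=s$, so that $S\subset H^s(\R\times\T^2)$, and take $\pi\ln t_k=\kappa^{-2}\tau_k$.
\end{proof}

For large final data the constant $K$ in Lemma \ref{Shadow} is large. We compensate by correcting the profile to high order, a classical device in long range scattering (see for instance \cite{GV}).

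\begin{proof}[Proof of Theorem \ref{Large}(i)]
Fix $b$ as in \eqref{Hb}, and write $S_k=S^{k,k,k}$ for integers $k\ge b+1$. Let $\Psi^\tau$ be the flow \eqref{Explicit}, let $\tau_n=\pi\ln T_n$, and let $\Psi_n=\Psi^{\tau_{n+1}-\tau_n}$.

The map $G\mapsto(\omega_p)_p$ is a bounded quadratic map from $S_k$ to $\ell^\infty_pH^k_\xi$. For real $\omega$, the multiplier $e^{-i\tau\omega}$ has norm $O((1+|\tau|\|\omega\|_{H^k})^k)$ on $\Sigma^{k,k}$. Hence, on the ball of radius $r$ in $S_k$, the map $\Psi^\tau$ and its first two real derivatives are bounded by $C_k(1+|\tau|+r)^{C_k}$.

By Proposition \ref{Struc}(ii),(iii), the difference $D_n=\Phi_n^{-1}-\Psi_n^{-1}$ maps the ball of radius $r\le c_0n^{1/2}$ in $S_{2k}$ into $S_k$ with Lipschitz constant $O((1+r)^4n^{-1-\gamma})$. Here $\gamma>0$ does not depend on $k$. Define
\[
E_n(H)=\Psi^{-\tau_n}\Phi_n^{-1}\Psi^{\tau_{n+1}}H-H=\int_0^1d\Psi^{-\tau_n}(\Psi^{\tau_n}H+\theta X)X\,d\theta,\qquad X=D_n\Psi^{\tau_{n+1}}H .
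\]
For large $n$, on each bounded subset of $S_{2k}$, the map $E_n$ is bounded and Lipschitz into $S_k$ with constants $O(n^{-1-\gamma/2})$.

Set $H^0_n=G(0)$ and $H_n^{j+1}=G(0)+\sum_{m\ge n}E_m(H^j_{m+1})$. By induction on $j$, for every $k$ and all $n\ge n(j,k)$, the term $H^j_n$ is well defined and $\|H_n^j-H_n^{j-1}\|_{S_k}\lesssim n^{-j\gamma/2}$. Therefore, in $S_k$,
\[
H^j_{n+1}+E_n(H^j_{n+1})-H_n^j=E_n(H^j_{n+1})-E_n(H^{j-1}_{n+1})=O(n^{-1-(j+1)\gamma/2}).
\]
Applying $\Psi^{\tau_n}$, we see that $F_n=\Psi^{\tau_n}H^j_n$ satisfies
\[
\|\Phi_n^{-1}F_{n+1}-F_n\|_{S_k}\lesssim n^{-1-j\gamma/2},\qquad\|F_n-G(\tau_n)\|_{S_k}\lesssim n^{-\gamma/4}.
\]

Now fix $k$, and attach the norms $\|\cdot\|_n$ to $S=S_k$. The $Z^b$ norm of $G(\tau_n)$ is constant, and its $S_k$ norm grows at most like a power of $\log n$. Thus $\|F_n\|_n\le\|G(0)\|_{Z^b}+1$ for large $n$. Take $R=2\|G(0)\|_{Z^b}+2$, then $j$ with $\alpha=j\gamma/2\ge4K+1$, and then $n_0$ large. Lemma \ref{Shadow}, whose proof uses only Proposition \ref{Struc}, gives a solution on $[T_{n_0},\infty)$ with $\|F(T_n)-F_n\|_{S_k}\lesssim n^{2\delta-1}$. Intermediate times are handled by Proposition \ref{Struc}(ii).
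\end{proof}

\section{Small data scattering}\label{SMS}\label{SScat}

We prove Theorem \ref{Scat} together with its versions in Theorem \ref{Tori}.

\subsection{Global bounds}
Lemma \ref{Start} gives the solution on $[0,T_1]$, with $\|F(t)\|_{S^+}\lesssim\varepsilon$. Since $S\subset Z^b$, Lemma \ref{Zbound} and \eqref{Cons} show that $\Phi_n$ satisfies \eqref{Zinc}. By Lemma \ref{Global} the solution is global, and $F_n=F(T_n)$ obeys $\|F_n\|_n^+\lesssim\varepsilon$. Proposition \ref{Struc}(ii) then yields
\[
\|F(t)\|_{Z^b}+\jb t^{-\delta}\|F(t)\|_{S^+}\lesssim\varepsilon .
\]
The decay estimate follows as in \eqref{Decay}.

\subsection{Asymptotic behavior}
Since $F_n=\Phi_n^{-1}F_{n+1}$, \eqref{Cons} gives
\[
\|\Psi_n^{-1}F_{n+1}-F_n\|_n\lesssim\varepsilon^3n^{-1-\gamma+6\delta}.
\]
Apply Lemma \ref{Shadow} to $\Theta_n=\Psi_n$, again with $n_0=1$, $R\sim\varepsilon$, $\eta\sim\varepsilon^3$ and $\alpha=\gamma/2$. We obtain an orbit of the limit system with $\|F_n-G_n\|_S\lesssim\varepsilon^3n^{2\delta-\gamma/2}$. Lemma \ref{Start} extends it back to $t=1$, where its norm in $S$ is $O(\varepsilon)$. On $I_n$ both solutions move by $O(\varepsilon^3n^{-1+6\delta})$, so \eqref{Asymp} holds with $c=\gamma/5$. \qed

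\begin{remark}\label{Compare}
The data space of \cite{HPTV} embeds in $S^{1,1,N}$ and in $S^{3/2,N+1,1}$. Theorems \ref{Scat} and \ref{Wave} give convergence in $S^{3/4,3/4,N}$ and in $S^{1,N,1}$. For small $\varepsilon$ the two constructions produce the same orbit, by the last assertion of Lemma \ref{Shadow} in $S^{3/4,3/4,1}$ with $\delta$ small. We thus recover convergence in $H^N\cap\jb x^{-1}L^2$. Similarly, if $xU_0\in L^2$ and $U_0\in L^2_xH^s_y$ with $s>3d/2$, as in \cite{Liu}, then $U_0\in S^{2/3,0,s/3}$ and Theorem \ref{Scat} applies.
\end{remark}

\section{Optimality of the exponents}\label{SSharp}

\begin{proof}[Proof of Theorem \ref{Sharp}]
(i) We follow the small dispersion argument of \cite{CCT}. Let $\theta=1$ if $\rho<\frac12$ and $\theta=0$ otherwise. Fix a nonzero radial $\phi\in C_c^\infty(\R^{1+d})$ supported in the unit ball. For $\kappa>0$ put $a=\kappa N^{d/2-s+\theta(1/2-\rho)}$. The hypothesis says that $a/N\to\infty$ as $N\to\infty$. The datum $U_0=a\phi(N^\theta x,Ny)$ has norm $O(\kappa)$ in $S^{\sigma,\rho,s}$.

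Write $U=aV(a^2t,N^\theta x,Ny)$. Then, on $\R\times(\R/2\pi N\Z)^d$,
\[
i\partial_tV+a^{-2}(N^{2\theta}\partial_x^2+N^2\Delta_y)V=|V|^2V .
\]
Fix $\tau$ and a large integer $k$. On $[0,\tau]$ the function $V^0=\phi e^{-it|\phi|^2}$ solves this equation up to an error $O(N^2/a^2)$ in $H^k$. The linear flow is unitary on $H^k$, which is an algebra uniformly in $N$. By Gronwall's lemma, $V$ exists on $[0,\tau]$ for large $N$, and $V-V^0\to0$ in $H^k$. Hence
\[
\liminf_{N\to\infty}\|F(\tau/a^2)\|_{S^{\sigma,\rho,s}}\gtrsim\kappa\,\big\||D_x|^{\theta\rho}|D_y|^sV^0(\tau)\big\|_{L^2(\R^{1+d})}.
\]
There is an open set on which $\partial_x|\phi|^2$ and $\partial_{y_1}|\phi|^2$ do not vanish. There $V^0(\tau)$ oscillates in $x$ and in $y_1$ with frequencies of size $\tau$, so the last norm tends to infinity with $\tau$. Choose $\kappa$ small, then $\tau$ large, and then $N$ large.

(ii) Apply the supposed bound to $U_0=\kappa f(x)$, with $f$ Schwartz. Divide by $\kappa$, let $\kappa\to0$, and then let $t\to\infty$. By \eqref{Factor} we get $\|\widehat f\|_{L^\infty}\lesssim\|f\|_{\Sigma^{\sigma,\rho}}$. For $\widehat f$ supported in $[-1,1]$ this is the embedding $H^\sigma\subset L^\infty$, which is false for $\sigma\le\frac12$.
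\end{proof}

\section{Additional estimates}\label{SAdd}

We use the following Strichartz estimates. Let $P_C$ project onto a cube of side $N\ge1$ in $\Z^d$. Then
\begin{equation}\label{Stri}
\|e^{it\Delta_y}P_Cf\|_{L^q([0,1]\times\T^d)}\lesssim N^{\kappa}\|f\|_{L^2}
\end{equation}
in these three cases, the center of the cube being irrelevant by Galilean invariance:
\begin{itemize}
\item $d=1$, $q=4$ and $\kappa=0$ \cite{Bo};
\item $d\ge2$, $A$ arbitrary, $q=4$ and any $\kappa>\frac{d-2}4$, by the discrete restriction theorem \cite[Theorem 2.2]{BD};
\item $d=4$, $A$ diagonal, $q>3$ and $\kappa=2-\frac6q$ \cite[Theorem 1.1]{KV}.
\end{itemize}
By Minkowski's inequality, \eqref{Stri} holds for functions with values in a Hilbert space $\cH$. The embedding of $V^2$ in the atomic space $U^q$ for $q>2$ \cite{HHK} extends it to time dependent profiles:
\begin{equation}\label{StriY}
\|e^{it\Delta_y}P_CF(t)\|_{L^q(I\times\T^d;\cH)}\lesssim N^\kappa\|P_CF\|_{Y^0(I;\cH)},\qquad|I|\le1 .
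\end{equation}

The next lemma is a Hilbert-valued form of the estimate behind \cite[Lemma 7.1]{HPTV}. Its proof for $d=4$ follows \cite{KV}.

\begin{lemma}\label{Bil}
Assume \eqref{Hb}. For Hilbert spaces $\cH,\cH'$ and any interval $I$,
\[
\int_I\int_{\T^d}\|e^{it\Delta_y}F\|_\cH^2\|e^{it\Delta_y}G\|_{\cH'}^2\,dy\,dt\lesssim(1+|I|)\|F\|^2_{Y^b(I;\cH)}\|G\|^2_{Y^0(I;\cH')}.
\]
\end{lemma}

\begin{proof}
We may assume that $|I|\le1$ and that only finitely many modes occur. For $d=1$, use H\"older's inequality and \eqref{StriY}. For $d\ge2$, let $u=e^{it\Delta_y}F$, $v=e^{it\Delta_y}G$ and
\[
J(N,N')=\int_I\int_{\T^d}\langle P_Nu,P_{N'}u\rangle_\cH\,\|v\|_{\cH'}^2\,dy\,dt,\qquad N'\le N .
\]
The first factor has frequencies $O(N)$. If we cut $v$ into cubes of side $N$, only pairs of cubes at distance $O(N)$ contribute, and $\sum_C\|P_CG\|_{Y^0}^2=\|G\|_{Y^0}^2$.

Four applications of \eqref{StriY} with $q=4$ give $J(N,N)^{1/2}\lesssim N^{2\kappa}\|P_NF\|_{Y^0}\|G\|_{Y^0}$. If $b>\frac{d-2}2$, we choose $2\kappa<b$ and conclude by the triangle inequality in $N$.

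In the remaining case $d=4$, $b=1$, we place $P_{N'}u$ in $L^7$ and the other three factors in $L^{7/2}$. This gives
\[
|J(N,N')|\lesssim N^{6/7}N'^{\,8/7}\|P_NF\|_{Y^0}\|P_{N'}F\|_{Y^0}\|G\|_{Y^0}^2 .
\]
Since $N^{6/7}N'^{\,8/7}=NN'(N'/N)^{1/7}$, Schur's test completes the proof.
\end{proof}

\begin{lemma}\label{Transfer}
Let $\cK^t:\cH\times\cH\times\cH\to\cH_0$, $t\in I$, be a measurable family of trilinear maps between Hilbert spaces, of norm at most $\Lambda$. Let $\cT(t)$ be the integral from $t_0\in I$ to $t$ of its lift applied to $F^1,F^2,F^3$. Then, for $r\ge0$,
\[
\|\cT\|_{Y^r(I;\cH_0)}\lesssim\Lambda(1+|I|)\sum_i\|F^i\|_{Y^r(I;\cH)}\prod_{j\ne i}\|F^j\|_{Y^b(I;\cH)}.
\]
\end{lemma}

\begin{proof}
Choose a partition $(t_k)$ for each of finitely many $p$. Let $K(t,p)$ equal $\cT(t_k,p)-\cT(t_{k-1},p)$ on $[t_{k-1},t_k)$, and let $V$ be the sum of the squared norms of all these increments. Then $\|K\|_{Y^0}^2\lesssim V$, and
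\[
V=\int_I\langle\partial_t\cT,K\rangle\,dt\le\Lambda\int_I\int_{\T^d}\|e^{it\Delta_y}K\|_{\cH_0}\prod_{j=1}^3\|e^{it\Delta_y}F^j\|_\cH\,dy\,dt .
\]
Given $i$, pair $F^i$ with one of the other arguments and $K$ with the remaining one. The Cauchy--Schwarz inequality and Lemma \ref{Bil} give
\[
\|\cT\|_{Y^0}\lesssim\Lambda(1+|I|)\|F^i\|_{Y^0}\prod_{j\ne i}\|F^j\|_{Y^b}
\]
for each $i$. The case $r>0$ follows from \eqref{Leib} in the periodic frequency.
\end{proof}

\begin{lemma}\label{Start}
Let $X$ be one of the spaces $S$, $S^+$ of Theorems \ref{Scat} and \ref{Tori}. If $F(t_0)$ is small in $X$ and $t_0\in[0,2\pi]$, then \eqref{NLS} has a solution with $F\in C([0,2\pi];X)$ and $\|F(t)-F(t_0)\|_X\lesssim\|F(t_0)\|_X^3$. The same holds on $[1,2\pi]$ for the two limit systems.
\end{lemma}

\begin{proof}
Write $X=S^{\sigma,\rho,s}$. For the limit systems, and for \eqref{NLS} when $\rho>\frac12$, apply the contraction principle with Lemmas \ref{Line} and \ref{Transfer}.

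Now let $\rho=0$, so that $A=\mathrm{Id}$. Takaoka and Tzvetkov \cite{TT} proved that
\[
\|e^{it\Delta}f\|_{L^4([0,1]\times\R\times\T)}\lesssim\|f\|_{L^2(\R\times\T)}.
\]
Together with Bernstein's inequality in the other $d-1$ periodic variables, this gives $\|e^{it\Delta}P_Cf\|_{L^4([0,1]\times\R\times\T^d)}\lesssim N^{(d-1)/4}\|f\|_{L^2}$. If $d=1$ or $s>\frac{d-1}2$, the $L^4$ argument of Lemma \ref{Bil} yields
\[
\|e^{it\Delta}F\,e^{it\Delta}G\|_{L^2([0,2\pi]\times\R\times\T^d)}\lesssim\|F\|_{Y^s(L^2_x)}\|G\|_{Y^0(L^2_x)}.
\]
As in Lemma \ref{Transfer}, the Duhamel term of $\cN^t$ is then a bounded trilinear map on $Y^s(L^2_x)$. By \eqref{Leib} in $x$, it is also bounded for the norm $(\sum_NN^{2\sigma}\|P_NF\|^2_{Y^s(L^2_x)})^{1/2}$. This norm controls $\sup_t\|F(t)\|_X$, and is comparable to $\|F\|_X$ for functions independent of time. The contraction principle applies in this norm.
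\end{proof}

\end{document}
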